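# Accessibility implies the Bernoulli property when the center is one-dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every accessible, volume-preserving, $C^2$ partially hyperbolic diffeomorphism with one-dimensional center is isomorphic to a Bernoulli shift. No assumption is made on the center Lyapunov exponent, on the existence or regularity of a center foliation, or on the rate of mixing. Consequently the Bernoulli property is $C^r$-dense among volume-preserving partially hyperbolic diffeomorphisms with one-dimensional center. In dimension three, tori tangent to $E^s\oplus E^u$ are the only obstruction to it.

## 1. Introduction

Let $M$ be a closed connected manifold with a smooth probability volume $m$. A diffeomorphism $f$ is *partially hyperbolic* if there are a $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles, a Riemannian metric, and $\lambda<1$ such that
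$$|Df\,v^s|\le\lambda\min(1,|Df\,v^c|),\qquad \lambda|Df\,v^u|\ge\max(1,|Df\,v^c|)$$
for all $x$ and all unit vectors $v^*\in E^*(x)$. It is *accessible* if any two points are joined by an *$su$-path*, that is, a finite concatenation of arcs in leaves of the strong foliations $W^s$ and $W^u$.

Rodriguez Hertz, Rodriguez Hertz and Ures [HHU1] classified the closed orientable irreducible 3-manifolds containing an Anosov torus. Their motivation was the conjecture that such tori are the only obstruction to ergodicity of conservative partially hyperbolic systems in dimension three. Fenley and Potrie [FP1, FP2] recently completed the proof of that conjecture.

The proof goes through accessibility, which for one-dimensional center implies the Kolmogorov property [BW, HHU2]. Whether accessibility implies the stronger Bernoulli property has remained open. The question is posed, for instance, by Dolgopyat, Kanigowski and Rodriguez Hertz [DKR, §1.2]. We answer it for one-dimensional center, on manifolds of any dimension.

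**Theorem A.** *Let $f$ be a $C^2$ partially hyperbolic diffeomorphism preserving $m$, with $\dim E^c=1$. If $f$ is accessible, then $(f,m)$ is isomorphic to a Bernoulli shift.*

**Corollary B.** *For $2\le r\le\infty$, the Bernoulli property holds on a $C^1$-open and $C^r$-dense subset of the $C^r$ volume-preserving partially hyperbolic diffeomorphisms with one-dimensional center.*

*Proof.* Accessibility holds on such a subset [HHU2]. ∎

**Corollary C.** *A $C^2$ volume-preserving partially hyperbolic diffeomorphism of a closed connected 3-manifold is Bernoulli unless it has an embedded torus tangent to $E^s\oplus E^u$. A closed connected orientable 3-manifold carries a non-Bernoulli diffeomorphism of this kind if and only if it is $\mathbb T^3$, the mapping torus of $-\mathrm{id}$, or the mapping torus of a hyperbolic automorphism of $\mathbb T^2$.*

*Proof.* If there is no such torus, then $f$ is accessible or Anosov. This follows from [HS], [FP1] and the preprint [FP2]; the combined statement is in [Fe, §3]. Theorem A covers the first case, and the second is classical.

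If there is such a torus, then $M$ contains an Anosov torus [HHU4]. Since $M$ is irreducible [BI], in the orientable case it belongs to the stated list [HHU1]. Each manifold on the list carries a non-ergodic example $(x,t)\mapsto(Ax,t)$. ∎

### Previously known results

The Bernoulli property was known under additional hypotheses:

- a nonzero center exponent (Pesin [Pe]);
- an isometric extension structure (Rudolph [Ru]) or a homogeneous structure (Kanigowski [Ka]);
- membership in a class of derived-from-Anosov maps of $\mathbb T^3$ (Ponce, Tahzibi and Varão [PTV]);
- exponential mixing [DKR].

Ponce [Po] and Carrasco and Rodriguez Hertz [CR] have Bernoulli results for Lyapunov stable or isometric centers. These overlap with the case treated, independently, in Section 5. Corollary B was known with $C^1$-density in place of $C^r$-density [BMVW]. The known conclusion in Corollary C was the Kolmogorov property.

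The main difficulty is the case in which the center exponent is zero and the center derivatives are unbounded. For two-dimensional center, the Kolmogorov property does not imply the Bernoulli property [KRV]. We do not treat accessible systems with higher-dimensional center.

### Outline

Put
$$S_n(x)=\log\|Df^n|E^c(x)\|\quad(n\in\mathbb Z),\qquad \varphi=S_1,\qquad Z_n=\sum_{k=0}^n e^{S_k}.$$
Two nearby unstable leaves can be matched along the orbit of $x$ for as long as $Z_n(x)$ stays bounded. Section 3 shows, roughly, that $f$ is Bernoulli if this lifetime has infinite *mean*, even when it is almost surely finite.

Section 4 verifies this condition for $f$ or $f^{-1}$ when the functions $S_n$ are not uniformly bounded. The only possible obstruction is a conformal measure, and accessibility excludes it.

Section 5 treats bounded $S_n$. There the law of the next $N$ iterates changes by about $N^{-1/2}$ along stable and unstable leaves, and it is nearly constant along center arcs much shorter than $N^{-1/2}$. A discrete Stokes formula then shows that it is nearly constant.

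Several ideas are borrowed. Finite-time holonomies appear in [BW, DKR], and the coupling of unstable discs in [Do]. Lemma 4.1 combines the transport of densities in [BW] with Sullivan's argument on conformal measures, as used in [DKN]. The use of $\int Z_n^{-1}\,dm$ comes from the theory of persistence probabilities [Mo]. Lemma 5.3 adapts the entropy proof of the Liouville property for random walks.

## 2. Preliminaries

From now on $f$ is as in Theorem A. Positive constants $C,c$ may change from line to line. They depend on $f$ and on data already fixed, but not on points, times or scales.

Rescale the metric so that balls of radius $100$ lie in charts where the metric and the splitting are nearly constant. Write $W^u_r(x)$ for a ball in an unstable leaf, $d^u$ for leaf distance, and $\operatorname{vol}$ for leaf volume. Let $\mu_x^r$ be normalized volume on $W^u_r(x)$, and put
$$\mu_x=\mu_x^1,\qquad A_rg(x)=\int g\,d\mu^r_x.$$

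We use the following standard facts, and their counterparts for $f^{-1}$.

**(F1)** There is $\theta\in(0,1)$ such that the invariant bundles are $\theta$-Hölder and local unstable leaves depend $\theta$-Hölder continuously on the point in the $C^1$ topology. The leaves are uniformly $C^2$. In particular $J^u=|\det Df|_{E^u}|$ is Lipschitz along them [HPS, PSW].

**(F2)** The unstable foliation is absolutely continuous with bounded Jacobians. The conditional measures of $m$ on unstable plaques have log-Lipschitz densities $\varrho$, given by
$$\varrho(y)/\varrho(x)=\prod_{k\ge1}J^u(f^{-k}x)/J^u(f^{-k}y).$$
Hence $\int A_rg\,dm\asymp\int g\,dm$ for $g\ge0$ and $r\le20$.

**(F3)** $(f,m)$ has the Kolmogorov property [BW].

**(F4)** Any two points are joined by an $su$-path with a uniformly bounded number of legs, each of length at most $1$ [Wi, §4].

### Finite-time holonomy

**Lemma 2.1.** *Let $d_k=d(f^kx,f^ky)$.*

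*(a) If $\varepsilon=\sum_{k=0}^nd_k\le c$, then for $E=E^u$ and $E=E^c$,*
$$\sum_{k=0}^n\operatorname{dist}(E(f^kx),E(f^ky))\le C\varepsilon^\theta.$$
*In particular $|S_k(x)-S_k(y)|\le C\varepsilon^\theta$ for $0\le k\le n$.*

*(b) If $d_k\le\varepsilon\le c$ for all $k\le0$, then $\operatorname{dist}(E^u(x),E^u(y))\le C\varepsilon$.*

*Proof.* Let $E$ be $E^u$ or $E^c\oplus E^u$, and put $a_k=\operatorname{dist}(E(f^kx),E(f^ky))$. Then $a_k\le Cd_k^\theta$.

Since $f$ is $C^2$, it induces a $C^1$ map of the Grassmann bundle. By domination, some iterate $p$ of this map contracts the fibers near $E$ by a factor $1/4$. Therefore
$$a_{k+p}\le \tfrac12a_k+Cd_k.$$
Summing gives (a) for these two bundles, and taking a supremum gives (b).

For $E^s\oplus E^c$, reverse time. Finally, $E^c$ is the transverse intersection of $E^s\oplus E^c$ and $E^c\oplus E^u$. ∎

**Lemma 2.2.** *Let $z,z'\in M$ and $n\ge0$, and put $\varepsilon(x)=d(z,z')^\theta Z_n(x)$. On $\{x\in W^u_{10}(z):\varepsilon(x)<c\}$ there is an injective $C^1$ map $h_n$ into $W^u_{11}(z')$ such that*
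$$\sum_{k=0}^nd(f^kx,f^kh_nx)\le C\varepsilon(x),$$
$$|\log\operatorname{Jac}h_n(x)|+\max_{0\le k\le n}|S_k(x)-S_k(h_nx)|\le C\varepsilon(x)^\theta.$$

*Proof.* Put $\delta=d(z,z')^\theta$. Take a continuous, locally invariant family of $C^1$ plaques $\widehat W(x)$ tangent to a narrow cone about $E^s\oplus E^c$ [HPS, Theorem 5.5]. The plaque $\widehat W(x)$ meets $W^u_{11}(z')$ at a point $x^*$, joined to $x$ in the plaque by a path $\gamma$ of length at most $C\delta$.

We claim that $\operatorname{length}(f^k\gamma)\le C_1\delta e^{S_k(x)}$ for $k\le n$. Suppose this holds before time $k$. If $c$ is small in terms of $C_1$, then $f^k\gamma\subset\widehat W(f^kx)$, and Lemma 2.1 gives $|S_k-S_k(x)|\le1$ on $\gamma$. For $v$ tangent to $\gamma$, the vector $Df^kv$ lies in the cone. Its norm is therefore comparable to that of its $E^s\oplus E^c$ component, which is at most $Ce^{S_k(x)}|v|$. This constant does not depend on $C_1$, so the claim follows by induction.

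Let $\pi$ be nearest-point projection to $W^u_1(f^nx^*)$, and define
$$h_nx=f^{-n}\pi f^nx.$$
Locally in $x$, $\pi$ is a fixed $C^1$ map, so $h_n$ is $C^1$. Also $d^u(f^kh_nx,f^kx^*)\le C\lambda^{n-k}\delta e^{S_n(x)}$, which gives the first estimate. The second follows from Lemma 2.1 and the formula
$$\operatorname{Jac}h_n(x)=\operatorname{Jac}(\pi|_{W^u})(f^nx)\prod_{k<n}\frac{J^u(f^kx)}{J^u(f^kh_nx)}.\tag{2.1}$$

Suppose $h_nx_1=h_nx_2$. Then the orbits of $x_1$ and $x_2$ stay $Cc$-close up to time $n$, and by induction they stay close in the leaf metric. Since $\pi$ is injective on a small unstable disc, $x_1=x_2$. ∎

Integrating over $z'$ and using (F2) gives a thickening estimate. If $A\subset W^u_{10}(z)$ and $Z_n\le R$ on $A$, then
$$m\Big\{y:\ \max_{0\le k\le n}|S_k(y)-S_k(x)|<1\text{ for some }x\in A\Big\}\ge cR^{-C}\operatorname{vol}(A).\tag{2.2}$$

### A Bernoulli criterion

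Fix a finite partition $\mathcal A_0$ of small diameter with piecewise smooth boundary, and define
$$\xi(x)=\{y\in W^u_1(x):\mathcal A_0(f^{-k}y)=\mathcal A_0(f^{-k}x)\text{ for all }k\ge0\}.$$
This is a measurable partition, and $f^{-1}\xi$ refines it. Summing the volumes of the $\lambda^kr$-neighborhoods of $\partial\mathcal A_0$ gives
$$m\{x:W^u_r(x)\not\subset\xi(x)\}\le Cr.\tag{2.3}$$

We write $m_x^\zeta$ for the conditional measures of a partition $\zeta$, and $m_A$ for the conditional measure on an atom $A$. Almost every atom of $f^i\xi$ has positive leaf volume and carries a density proportional to $\varrho$. Modulo zero, it is a countable union of atoms of $f^{i-1}\xi$.

For probability measures $\sigma,\sigma'$, let
$$\mathcal W_N(\sigma,\sigma')=\inf\mathbb E\,\frac1N\sum_{i<N}d(f^iy,f^iy'),$$
where the infimum is over couplings $(y,y')$ of $\sigma$ and $\sigma'$. This is a jointly convex metric, bounded by a constant times the total variation distance $\|\sigma-\sigma'\|$. Applying $f^k_*$ to both measures changes it by at most $C|k|/N$. Put
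$$\delta_N(x,y)=\mathcal W_N(m_x^\xi,m_y^\xi).$$

**Lemma 2.3** (cf. [OW])**.** *If $\iint\delta_N\,dm\,dm\to0$, then $f$ is Bernoulli.*

*Proof.* Let $\mathcal A$ be a finite partition with piecewise smooth boundary, with past $\mathcal A^-=\bigvee_{k\ge1}f^k\mathcal A$. As in (2.3), the set
$$G_J=\{x:(f^{-J}\xi)(x)\subset\mathcal A^-(x)\}$$
has measure tending to $1$ as $J\to\infty$. On $G_J$, the partitions $f^{-J}\xi$ and $f^{-J}\xi\vee\mathcal A^-$ have the same conditional measures. By convexity,
$$\int\mathcal W_N(m_x^{\mathcal A^-},m)\,dm\le\iint\delta_N+CJ/N+Cm(M\setminus G_J).$$
So the left side tends to zero.

In a coupling with one marginal $m$ and mean orbit distance $w$, the expected frequency of disagreement of $\mathcal A$-names is at most $w/r+Cr$, for every $r>0$. Hence $\mathcal A$ is very weak Bernoulli. Apply this to a refining sequence of partitions with diameters tending to zero. Ornstein's theorems [Or] then give the result. ∎

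## 3. Coupling with infinite mean lifetime

**Proposition 3.1.** *Put $p_n(R)=m\{Z_n\le R\}$. Suppose that $\int\varphi\,dm\le0$ and that, for some $R_0\ge1$,*
$$\sum_np_n(R_0)=\infty,\qquad\sup_n\frac{p_n(R)}{p_n(R_0)}<\infty\quad\text{for every }R.\tag{3.1}$$
*Then $f$ is Bernoulli.*

*Proof.* **Step 1: reduction to one move.** Let $\eta=f^{-J}\xi$ with $J\ge0$. A *move* from a pair $(A,A')$ of $\eta$-atoms is a random triple $(\tau,B,B')$, where $\tau\ge1$ is an integer, $B$ and $B'$ are atoms of $f^{-\tau}\eta$, and
$$\mathbb E\,m_B=m_A,\qquad\mathbb E\,m_{B'}=m_{A'}.$$
Its *cost* is the supremum of $\sum_{i<\tau}d(f^iy,f^iy')$ over $y\in B$ and $y'\in B'$.

We prove the following statement. All choices in its proof can be made measurably.

> $(*)$ For every $\varepsilon>0$ there are $J$, $\tau_{\max}$, and a set of *good* $\eta$-atoms of total measure at least $1-\varepsilon$, such that every pair of good atoms has a move with $\tau\le\tau_{\max}$ and $\mathbb E(\text{cost})\le\varepsilon\,\mathbb E\tau$.

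Assume $(*)$. For all other pairs, use the move with $\tau=1$ and independent subatoms. Start with a pair of atoms drawn from $m\times m$, make a move, pass to $(f^\tau B,f^\tau B')$, and repeat.

The pullbacks of the successive atoms are nested and shrink to points $y,y'$. Given the history up to any move, each point is distributed according to the conditional measure on its current atom. In particular both points have unconditional law $m$.

Consider the moves starting before time $N$. Those from good pairs have expected total cost at most $\varepsilon(N+\tau_{\max})$. Each other move starts at a time $i$ when $f^iy$ or $f^iy'$ lies in a bad atom, so their expected number is at most $2\varepsilon N$. Thus
$$\limsup_N\iint\mathcal W_N(m_x^\eta,m_{x'}^\eta)\,dm\,dm\le C\varepsilon.$$
By convexity the same bound holds for $\xi$, and Lemma 2.3 applies.

**Step 2: good atoms.** Let $\delta>0$ be small, and choose $J$ so that the atoms of $\eta$ have leaf diameter at most $\delta$.

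Since $\int\varphi\,dm\le0$, the leaves of $W^u$ are almost everywhere the Pesin unstable manifolds. Sets saturated by these manifolds belong to the Pinsker algebra [LY, Theorem B], which is trivial by (F3). The reverse martingale theorem therefore gives $m(O\mid f^T\eta)\to m(O)$ for every ball $O$.

Apply this to a finite cover by small balls, and use (2.3). For some $T\ge1$, atoms $A$ of total measure at least $1-\varepsilon$ have the following property: *for every $o\in M$ there is $z$ with $d(z,o)<\delta$ and $W^u_{10}(z)\subset f^TA$.* These are the good atoms. There is also $c_T>0$ such that $f^T_*m_A\ge2c_T\operatorname{vol}$ on $f^TA$.

**Step 3: a randomized stopping rule.** In the rest of the proof, $C$ and $c$ are independent of $\delta$, $T$ and $n$. For large $n$ put
$$\ell_n=\sum_{k\le n}p_k(R_0),\qquad L_R(x)=\#\{0\le k\le n:Z_k(x)\le R\}.$$
By (2.2) and (3.1),
$$\int_{W^u_{10}(z)}L_R\,d\operatorname{vol}\le C(R)\,\ell_n\quad\text{for every }z.\tag{3.2}$$
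By (F2) there is $o=o(n)$ with $\int L_{R_0}\,d\mu_o\ge c\ell_n$. For small $\delta$, Lemma 2.2 then gives
$$\int_{W^u_2(z)}L_{2R_0}\,d\operatorname{vol}\ge c\,\ell_n\quad\text{whenever }d(z,o)<\delta.\tag{3.3}$$

Let $\hat S_i(x)$ be the infimum of $S_i$ on $(f^{-i}\eta)(x)$, so that $\hat S_i=S_i+O(\delta^\theta)$. Put $\hat Z_k=\sum_{i=0}^ke^{\hat S_i}$ and $\hat Z_{-1}=0$. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,2R_0]$ and to $0$ on $[3R_0,\infty)$. Define
$$b_k=\chi(\hat Z_{k-1})-\chi(\hat Z_k)\quad(0\le k<n),\qquad b_n=\chi(\hat Z_{n-1}).$$
These functions are nonnegative and sum to $1$. Each $b_k$ is constant on atoms of $f^{-k}\eta$, and vanishes unless $Z_k\le R_1$, for a fixed $R_1$. Moreover
$$\sum_k(k+1)b_k\ge L_{2R_0}.\tag{3.4}$$

Let $A,A'$ be good. Choose discs $V=W^u_{10}(z)\subset f^TA$ and $V'=W^u_{10}(z')\subset f^TA'$, with $z$ and $z'$ within $\delta$ of $o$. Let $\rho:M\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B(o,3)$ and to $0$ outside $B(o,4)$. Set
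$$\sigma=\sum_B\Big(\int_B\rho\,d\operatorname{vol}\Big)m_B,\qquad\sigma_k=b_k\sigma,$$
where the sum is over the $\eta$-atoms $B\subset V$. The measure $\sigma$ is supported in $W^u_5(z)$ and has density $\rho+O(\delta)$. Define $\sigma'$ and $\sigma'_k$ on $V'$ in the same way.

Draw a pair $(k,x)$ as follows. The index $k$ and point $x$ have joint weight $c_T\,\sigma_k(dx)$, and the remaining mass $f^T_*m_A-c_T\sigma$ is assigned the index $0$. The expected conditional measure on the atom $(f^{-k}\eta)(x)$ is then exactly $f^T_*m_A$. Draw $(k',x')$ similarly from $A'$.

**Step 4: matching.** Let $h_k$ be given by Lemma 2.2 for $z,z'$, and put $\kappa=\delta^{\theta^2}$. At points where the density of $\sigma_k$ is positive, it differs from the density of the pullback $h_k^*\sigma'_k$ by at most
$$C\kappa\,e^{S_k}\quad(k<n),\qquad C\kappa\quad(k=n).$$
Indeed, for $k<n$ the number $b_k$ is the integral of $|\chi'|$ over an interval of length $e^{\hat S_k}$. Passing from $x$ to $h_kx$ changes the position of this interval by $O(\kappa)$, and its length by a factor $1+O(\kappa)$.

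Multiply these errors by $k+1$ and sum over the indices with $Z_k(x)\le R_1$. For these indices $k+1\le L_{R_1}(x)$, and the sum of the $e^{S_k(x)}$ is at most $R_1$. So the result is at most $C\kappa L_{R_1}(x)$. With $\nu_k=\min(\sigma_k,h_k^*\sigma'_k)$, (3.2) gives
$$\sum_k(k+1)\big(\|\sigma_k\|-\|\nu_k\|\big)\le C\kappa\ell_n.$$
Exchanging the two discs shows that $\sum_k(k+1)(\|\sigma'_k\|-\|\sigma_k\|)^+\le C\kappa\ell_n$. Hence the displayed bound also holds with $\sigma'_k$ in place of $\sigma_k$.

Couple the two draws so that $(k',x')=(k,h_kx)$ on the mass $c_T\nu_k$, and couple the unmatched mass independently. If $k\ne k'$, replace the coarser atom by a random subatom of $f^{-\max(k,k')}\eta$. Pulling back by $f^{-T}$ gives a move with $\tau=T+\max(k,k')\le T+n$.

A matched pair costs at most $CT$, by Lemma 2.2 and backward contraction within atoms. An unmatched pair costs at most $C(T+k+k')$. Together with (3.3) and (3.4), this gives
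$$\mathbb E(\text{cost})\le CT+Cc_T\kappa\ell_n,\qquad\mathbb E\tau\ge c\,c_T\ell_n.$$
Choose first $\delta$ small, then $T$, and then $n$ large. Since $\ell_n\to\infty$, this proves $(*)$. ∎

## 4. Unbounded center derivatives

Call a probability measure $\nu$ *conformal* if it satisfies both of the following conditions.

1. $\nu(fA)=\int_Ae^{\varphi/2}\,d\nu$ for all Borel sets $A$.
2. The conditional measures of $\nu$ on stable plaques and on unstable plaques have positive densities whose logarithms are uniformly $\theta$-Hölder.

**Lemma 4.1.** *If a conformal measure exists, then $\sup_{x,n}|S_n(x)|<\infty$.*

*Proof.* Put
$$Q(x,r)=\exp_x\{v:|v^s|,|v^c|,|v^u|\le r\},\qquad q(x,r)=\frac{\nu(Q(x,r))}{m(Q(x,r))}.$$
We first show that, for small $r$,
$$q(x,r)\le(1+Cr^\theta)\,e^{-\varphi(x)/2}\,q(fx,r'),\qquad r'=(1+Cr^\theta)e^{\varphi(x)}r.\tag{4.1}$$

In the chart at $fx$, the set $fQ(x,r)$ lies in a product $P^s\times I\times P^u$ of volume at most $(1+Cr)\,m(Q(x,r))$. Here $P^s$ and $P^u$ are ellipsoids with axes comparable to $r$, and $I$ is an interval of radius $(1+Cr)e^{\varphi(x)}r$.

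At this scale, unstable plaques are graphs over $E^u(fx)$ with slope $O(r^\theta)$. The conditional densities of $\nu$ on them are constant up to a factor $1+O(r^\theta)$. Replace $P^u$ by the ball of radius $e^{\varphi(x)}r$, and enlarge the other two factors by $1+Cr^\theta$. Comparing plaque by plaque shows that the ratio of $\nu$-measure to volume is multiplied by at least $1-Cr^\theta$. Do the same with $P^s$, and use condition 1. This proves (4.1).

Iterating (4.1) gives
$$q(x,r)\le Ce^{-S_n(x)/2}\,q\big(f^nx,\,2re^{S_n(x)}\big)\quad\text{if }\sum_{k=0}^n\big(re^{S_k(x)}\big)^\theta\le c.\tag{4.2}$$
The same statement holds for $f^{-1}$.

Now let $y$ lie on the stable leaf of $x$, at leaf distance at most $1$. For $k\ge0$,
$$|S_k(x)-S_k(y)|\le C,\qquad d(f^kx,f^ky)\le C\lambda^k\min(1,e^{S_k(x)}).$$
Let $n$ be the first time at which $\lambda^n\min(1,e^{S_n(x)})\le re^{S_n(x)}$. Then $n\le C|\log r|$, and for $k<n$,
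$$re^{S_k(x)}\le\min(\lambda^k,re^{Ck})\le r^c.$$
Thus the sum in (4.2) tends to zero with $r$, uniformly in $x$. Moreover
$$Q\big(f^nx,2re^{S_n(x)}\big)\subset Q\big(f^ny,Cre^{S_n(x)}\big).$$
Apply (4.2) forward from $x$ and backward from $f^ny$. The exponential factors cancel up to a constant, and we obtain $q(x,r)\le Cq(y,Cr)$.

Unstable legs are treated symmetrically. By (F4), therefore, $q(x,r)\le Cq(y,Cr)$ for *all* $x,y\in M$ and all small $r$. Fubini's theorem gives $\int q(x,r)\,dm(x)\asymp1$, so $q\asymp1$ uniformly.

Hence $\nu=gm$ with $g\asymp1$. Condition 1 gives $g\circ f^n=e^{S_n/2}g$ almost everywhere. Since $S_n$ is continuous, the lemma follows. ∎

**Lemma 4.2.** *Suppose that some unstable leaf has a subset of positive leaf volume on which $\sup_{n\ge0}S_n<\infty$ and $Z_\infty=\infty$. Then a conformal measure exists.*

*Proof.* **Step 1: many orbit segments.** Put $w_k=e^{S_k/2}$ and $Y_n=\sum_{k=0}^nw_k$. Choose a set $A\subset W^u_{10}(z)$ of positive volume on which $Z_\infty=\infty$ and $w_k\le K$ for all $k\ge0$.

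On $A$ we have $Y_n\to\infty$ and $\sum w_n^2=\infty$, whereas $\sum w_n/Y_n^2<\infty$. Hence $w_n\ge Y_n^{-2}$ infinitely often. It follows that, for infinitely many powers of two $N$,
$$\sum_n\operatorname{vol}\{x\in A:N\le Y_n<2N,\ w_n\ge(2N)^{-2}\}\ge1/N.$$
On these sets $Z_n\le2KN$. Give $M\times\mathbb N$ the product of $m$ and counting measure. By (2.2), the set
$$\mathcal S_N=\Big\{(x,n):\ \max_{k\le n}w_k\le2K,\ \ \tfrac N2\le Y_n\le4N,\ \ w_n\ge N^{-3}\Big\}$$
has measure at least $N^{-C}$ for infinitely many $N$.

**Step 2: a deviation estimate.** Cover $M$ by finitely many small unstable foliation boxes. On a plaque with base point $y_0$, define
$$\varrho^u(y)=\varrho(y)\exp\Big(\frac12\sum_{i\ge1}\big[\varphi(f^{-i}y)-\varphi(f^{-i}y_0)\big]\Big).$$
An *unstable test function* is a continuous function, compactly supported in one box and uniformly Lipschitz along plaques, whose integral against $\varrho^u$ vanishes on every plaque. Define stable test functions in the same way using $f^{-1}$.

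*Claim.* Fix an unstable test function $g$ and $\varepsilon>0$. For all $t,a,u>0$, the set of pairs $(x,n)$ satisfying
$$\max_{k\le n}tw_k\le2K,\qquad tw_n\ge a,\qquad\sum_{k=0}^ntw_k\,(g\circ f^k-\varepsilon)\ge u$$
has measure at most $Ca^{-1}e^{-cu}$.

To prove this, fix a large integer $j$ and then a small $\beta>0$. For $k\ge j$ put
$$v_k=\min(2K,tw_{k-j})\,\frac{w_k}{w_{k-j}},\qquad M_k=\exp\Big(\beta\sum_{\substack{j\le l<k\\ l\equiv k\ (\mathrm{mod}\ j)}}v_l\,(g\circ f^l-\varepsilon)\Big).$$
Then $v_k\le C_j$, where $C_j$ denotes constants depending on $j$ but not on $k$ or $t$. By backward contraction, on each plaque
$$\big((M_kv_k)\circ f^{-k}\big)\,\varrho=\text{const}\cdot\varrho^u\cdot\big(1+O(\lambda^{\theta j}+\beta C_j)\big).$$
For suitable $j$ and $\beta$, the definition of a test function therefore gives
$$\Big|\int M_kv_k\,(g\circ f^k)\,dm\Big|\le\frac\varepsilon3\int M_kv_k\,dm.$$
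Expanding $M_{k+j}/M_k$ to second order, and decreasing $\beta$ if necessary, we get
$$\int M_{k+j}\,dm\le\int M_k\,dm-\frac{\beta\varepsilon}3\int M_kv_k\,dm.$$
Since $M_k=1$ for $j\le k<2j$, this yields $\sum_{k\ge j}\int M_kv_k\,dm\le C$.

Suppose $(x,n)$ is as in the claim, with $n\ge j$. Then $v_k=tw_k$ for $j\le k\le n+j$. Splitting the sum into residue classes modulo $j$, we find $k\in(n,n+j]$ with
$$M_k\ge e^{\beta(u-C_j)/j},\qquad v_k\ge a/C_j.$$
Markov's inequality gives the required bound. Pairs with $n<j$ have total measure at most $j$, and occur only for bounded $u$ and $a$. This proves the claim.

**Step 3: the limit measure.** Apply the claim to $\pm g$ with $t=1$, $a=N^{-3}$ and $u=\varepsilon N$. Outside a subset of $\mathcal S_N$ of measure $O(N^3e^{-cN})$, we have
$$\Big|\sum_{k=0}^nw_k(x)\,g(f^kx)\Big|\le5\varepsilon N.\tag{4.3}$$

The same is true for stable test functions. To see this, use the measure-preserving map $(x,n)\mapsto(y,n)=(f^nx,n)$. Choose a power of two $t$ with $t\le w_n(x)<2t$; there are $O(\log N)$ possibilities. Then
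$$te^{S_{-i}(y)/2}=\gamma\,w_{n-i}(x),\qquad \gamma=t/w_n(x)\in(\tfrac12,1].$$
So the claim for $f^{-1}$ applies with $a=1/2$ and $u=\varepsilon N/2$.

The exceptional sets are exponentially small, while $\mathcal S_N$ has measure at least $N^{-C}$. Take a countable uniformly dense set of test functions. By a diagonal argument, we can choose $(x,n)\in\mathcal S_N$ along a subsequence so that the measures
$$Y_n(x)^{-1}\sum_{k=0}^nw_k(x)\,\delta_{f^kx}$$
converge to a probability measure $\nu$ annihilating every test function.

The weights are bounded and $Y_n\to\infty$, so $\int(h\circ f)\,e^{\varphi/2}\,d\nu=\int h\,d\nu$ for every continuous $h$. This is condition 1.

For condition 2, fix a bump function $\chi$ of the plaque coordinate in a box. If $h$ is continuous, compactly supported in the box and uniformly Lipschitz along plaques, then
$$h-\chi\,\frac{\int h\varrho^u}{\int\chi\varrho^u}$$
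is a test function, the integrals being taken plaque by plaque. Hence the unstable conditional densities of $\nu$ are proportional to $\varrho^u$. The stable case is the same. ∎

**Proposition 4.3.** *If $\sup_{x,n}|S_n(x)|=\infty$, then $f$ is Bernoulli.*

*Proof.* If $m\{Z_\infty<\infty\}>0$, then $\int\varphi\,dm\le0$, and $p_n(R_0)$ is bounded below for some $R_0$. So Proposition 3.1 applies.

Assume now that $Z_\infty=\infty$ almost everywhere. Then $\int\varphi\,dm\ge0$. By (2.2), $Z_\infty=\infty$ almost everywhere on *every* unstable leaf. Lemmas 4.1 and 4.2 give
$$\sup_{n\ge0}S_n=\infty\quad\text{almost everywhere on every unstable leaf.}\tag{4.4}$$
We use this to verify (3.1) for $f^{-1}$.

**Large increases of $S_n$ are likely.** Choose $C_0$ such that $|S_k(y)-S_k(y')|\le C_0$ whenever $k\ge0$ and $d^u(f^ky,f^ky')\le1$. Let $H$ be large. By (4.4), lower semicontinuity and compactness, there is $T$ such that for every $x$ the set
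$$\Big\{y\in W^u_{1/2}(x):\max_{0\le k\le T}S_k(y)>H+C_0\Big\}$$
has $\mu_x$-measure at least $c_0$. The constant $c_0>0$ is independent of $H$.

For each $y$ in this set, choose a corresponding time $k$ and put $B_y=f^{-k}W^u_1(f^ky)$. If $H$ is large, then $k$ is large and $B_y\subset W^u_1(x)$. Also $S_k\ge H$ on $B_y$.

Choose disjoint sets $B_y$ greedily, in order of increasing $k$. Their enlargements $f^{-k}W^u_2(f^ky)$ cover the set above. By bounded distortion, the numbers
$$q_j=\inf_x\mu_x\Big\{\max_{0\le k\le jT}S_k\ge jH\Big\}$$
satisfy $q_j\ge c_1q_{j-1}$, with $c_1$ independent of $H$ and $T$. Fix $H$ so large that $c_1\ge e^{-H/4}$. Then
$$q_j\ge e^{-jH/4}.\tag{4.5}$$

**Verification of (3.1).** Put
$$Z_n^-=\sum_{k=0}^ne^{S_{-k}},\qquad p_n^-(R)=m\{Z_n^-\le R\}.$$
Suppose $Z_n^-(x)\le R$, and let $j=\lceil2H^{-1}\log R\rceil$. Then $Z_n^-\le CR$ on $W^u_1(x)$.

Let $y\in W^u_1(x)$ satisfy $\max_{0\le k\le jT}S_k(y)\ge jH$. As in Pliss's lemma, choose $i\in[0,jT]$ maximizing $S_i(y)-iH/(2T)$. Then
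$$S_i(y)\ge jH/2,\qquad S_l(y)-S_i(y)\le-(i-l)H/(2T)\quad(0\le l\le i).$$
Consequently
$$Z_n^-(f^iy)\le Z^-_{n+i}(f^iy)=e^{-S_i(y)}Z_n^-(y)+\sum_{l=1}^ie^{S_l(y)-S_i(y)}\le R_0,$$
where $R_0$ is independent of $n$ and $R$.

By (4.5), the set $\bigcup_{i=0}^{jT}f^{-i}\{Z_n^-\le R_0\}$ thus has $\mu_x$-measure at least $cR^{-1/2}$. Integrating over $x$ and using (F2),
$$p_n^-(R)\le CR^{1/2}(jT+1)\,p_n^-(R_0)\le CR^{3/4}\,p_n^-(R_0).$$
This is the second condition in (3.1).

It also gives
$$C\,p_n^-(R_0)\ge\int_1^\infty\frac{p_n^-(R)}{R^2}\,dR=\int\frac{dm}{Z_n^-}=\int\frac{e^{S_n}}{Z_n}\,dm,$$
where we used $Z_n^-\circ f^n=e^{-S_n}Z_n$. Since $Z_n\to\infty$ almost everywhere, the series $\sum_n(Z_n-Z_{n-1})/Z_n$ diverges almost everywhere. Thus $\sum_np_n^-(R_0)=\infty$.

Proposition 3.1 shows that $f^{-1}$, and hence $f$, is Bernoulli. ∎

## 5. Bounded center derivatives

In this section assume $\sup_{x,n}|S_n(x)|<\infty$.

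### 5.1. The center flow

The bounded function $u=\limsup_nS_n$ solves $\varphi=u-u\circ f$. For accessible, center bunched, volume-preserving $C^2$ maps, a Hölder function which is a measurable coboundary is a Hölder coboundary [Wi, Theorem A]. Center bunching is automatic here. Thus $E^c$ carries a $Df$-invariant Hölder norm.

Factors and roots of Bernoulli automorphisms are Bernoulli [Or]. We may therefore pass to a connected double cover, or to $f^2$, and assume that $E^c$ is spanned by a $Df$-invariant Hölder vector field $X$. The cover is still accessible. Otherwise it would have two accessibility classes, each projecting bijectively onto $M$; both would be compact by (F4), contradicting connectedness.

Bounded center derivatives imply that $E^c$, $E^s\oplus E^c$ and $E^c\oplus E^u$ are uniquely integrable [HHU3, §7]. Hence $X$ generates a continuous flow $\psi_t$ commuting with $f$.

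This flow permutes stable leaves. Indeed, if $y\in W^s_1(x)$ and $t$ is small, then $\psi_ty\in W^s(\psi_{t'}x)$ for some small $t'$, and forward iteration forces $t'=t$. It likewise permutes unstable leaves. It need not preserve the measure class of $m$. We use it only for $|t|\le t_1$, where $t_1$ is a small constant.

Let $\alpha$ be the Hölder $1$-form with $\alpha(X)=1$ and kernel $E^s\oplus E^u$. Decreasing $\theta$, assume that $\alpha$ is $\theta$-Hölder. For nearby $x,y$, define a point $w(x,y)$ and a small number $\Delta(x,y)$ by
$$w(x,y)\in W^s_{\rm loc}(x)\cap W^u_{\rm loc}(\psi_{-\Delta(x,y)}y).$$
Thus $x$ is joined to $y$ by a stable arc, an unstable arc, and a flow arc of duration $\Delta(x,y)$. Each has length $O(d(x,y))$. Integrating $\alpha$ along this path gives, in a chart,
$$\Delta(x,y)=\alpha_x(y-x)+O\big(d(x,y)^{1+\theta}\big).\tag{5.1}$$

In particular, on a local center-unstable leaf, the flow time labeling the unstable plaques is a $C^1$ function with differential $\alpha$. Define
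$$m_{y,r}=\int_{-r}^r\int_{W^u_r(\psi_ty)}\operatorname{vol}|_{W^s_r(w)}\ d\operatorname{vol}(w)\,dt.$$
For small $r$, the coarea formula and absolute continuity of $W^s$ give
$$c\,m|_{B(y,cr)}\le m_{y,r}\le C\,m|_{B(y,Cr)}.\tag{5.2}$$

Fix $t$. Let $\pi(x)$ be the point of $W^u_1(\psi_tx)$ nearest to $x$, and put $h_k=f^{-k}\pi f^k$. By Lemma 2.1(b), $\pi$ maps $W^u(x)$ to $W^u(\psi_tx)$ by a $C^1$ local diffeomorphism which distorts lengths by $1+O(|t|)$. The leaves are complete and simply connected, so this map is a diffeomorphism. Furthermore
$$d^u(h_kx,\psi_tx)\le C|t|\lambda^k.\tag{5.3}$$
Formula (2.1) becomes
$$\log\operatorname{Jac}h_k=\sum_{i<k}\zeta\circ f^i+B\circ f^k+O(|t|\lambda^k),\qquad|\zeta|+|B|\le C|t|,\tag{5.4}$$
where
$$\zeta=\log\frac{J^u}{J^u\circ\psi_t},\qquad B=\log\operatorname{Jac}\pi+\sum_{l\ge1}\log\frac{J^u\circ f^{-l}\circ\psi_t}{J^u\circ f^{-l}\circ\pi}.$$

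Since $h_k$ is $C^{k+1}$-Lipschitz along leaves for a constant $C$, (5.3) shows that $\psi_t$ is Hölder along unstable leaves. The same holds along stable leaves. Using the three-arc paths above, $\psi_t$ is Hölder on $M$, uniformly for $|t|\le t_1$.

### 5.2. Two estimates on volume

Call a family of functions depending on $N$ *tame* if there are $\beta,K>0$ such that, for large $N$, their sup norms and $\beta$-Hölder constants are at most $N^K$. Tameness is preserved by products, by composition with $\psi_t$, and by averaging over stable or unstable balls of radius between $1/N$ and $1$.

**Lemma 5.1.** *For a tame family $g\ge0$ and $|t|\le t_1$,*
$$\int g\circ\psi_t\,dm\le CN^{C|t|}\Big(\int g\,dm+\frac1N\Big),$$
*where $C$ depends only on $f$, $\beta$ and $K$.*

*Proof.* Fix a small $r$ for which (5.2) applies at radius $2r$; we take $t_1\ll r$. By (5.3), there is $k=O(\log N)$ with $|g\circ\psi_t-g\circ h_k|\le1/N$. By (5.4), $|\log\operatorname{Jac}h_k|\le C|t|\log N$. Hence
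$$\int_{W^u_r(x)}g\circ\psi_t\ d\operatorname{vol}\le CN^{C|t|}\int_{W^u_{2r}(\psi_tx)}g\ d\operatorname{vol}+C/N.$$
The same inequality holds for stable leaves.

Apply the stable version to $g$. Then apply the unstable version to the tame function $w\mapsto\int_{W^s_{2r}(w)}g\,d\operatorname{vol}$. We obtain
$$\int g\circ\psi_t\,dm_{y,r}\le CN^{C|t|}\Big(\int g\,dm_{y,2r}+\frac1N\Big).$$
Use (5.2) and a finite cover of $M$. ∎

**Lemma 5.2.** *For all $n$ and $0<|t|\le t_1$,*
$$\int|\operatorname{Jac}h_n-1|\,dm\le C\Big(|t|+nt^2\log\tfrac1{|t|}\Big)^{1/2}.$$

*Proof.* The bijection $G_k=\pi^{-1}h_k$ preserves each unstable leaf and moves points along it by $O(|t|)$. Its Jacobian $j_k$ with respect to $m$ satisfies $\int j_k\,dm=1$ and
$$\log j_k(x)=\log\operatorname{Jac}h_k(x)-\log\operatorname{Jac}\pi(G_kx)+\log\frac{\varrho(G_kx)}{\varrho(x)}.\tag{5.5}$$
Put $a_k=-\int\log j_k\,dm$.

Choose $k\asymp\log(1/|t|)$ with $\lambda^k\le|t|$. The functions $j_k$ and $j_{2k}$ have mean $1$ and equal $1+O(k|t|)$. Therefore $a_k$ and $a_{2k}$ are $O(k^2t^2)$.

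Now compare the integrals of (5.5) at $k$ and at $2k$, term by term.

- By (5.4), the first terms differ by $k\int\zeta\,dm+O(t^2)$.
- By change of variables, each second term has integral $-\int\log\operatorname{Jac}\pi\,dm+O(kt^2)$.
- By (5.3), the third terms differ by $O(t^2)$.

It follows that $|\int\zeta\,dm|\le Ckt^2$.

For arbitrary $n$, (5.4) and (5.5) now give $a_n\le C|t|+Cnt^2\log(1/|t|)$. Pinsker's inequality gives $\|j_n-1\|_{L^1}^2\le2a_n$. Finally, $\operatorname{Jac}h_n=(1+O(|t|))\,j_n$. ∎

### 5.3. An almost invariant pseudometric

Since $Z_{2N}\le CN$, Lemma 2.2 gives
$$\mathcal W_N(f^k_*\mu_x^r,f^k_*\mu_y^r)\le CN^2d(x,y)^{\theta^2}\qquad(0\le k\le N,\ \ 1/N\le r\le1).\tag{5.6}$$
Indeed, put $\delta=d(x,y)^\theta$. We may assume that $N\delta$ is small, since otherwise the bound is trivial. The map $h_{2N}$ of Lemma 2.2 has orbit error $O(N\delta)$ and Jacobian error $O((N\delta)^\theta)$. It loses mass $O(N\delta/r)$ at the boundary of the ball.

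**Lemma 5.3.** *Fix $\varepsilon\in(0,1/2)$. For every large $N$ there is $k\in[\varepsilon N,2\varepsilon N]$ such that the pseudometric*
$$D(x,y)=\mathcal W_N(f^k_*\mu_x,f^k_*\mu_y)$$
*has the following properties.*

*(a) There is a tame function $g\ge0$, with $\int g\,dm\le C_\varepsilon N^{-1/2}\log N$, such that*
$$D(x,y)\le C\big(g(x)+g(y)\big)\quad\text{for }y\in W^s_{1/2}(x)\cup W^u_{1/2}(x).$$

*(b) $\int D(x,\psi_tx)\,dm\le C\big(|t|+Nt^2\log\frac1{|t|}\big)^{1/2}$.*

*(c) For $i=0,1$, we have $\int\mathcal W_N(f^k_*m_x^{f^{-i}\xi},f^k_*\mu_x)\,dm\to0$.*

*Proof.* For (b), couple $\mu_x$ and $\mu_{\psi_tx}$ using the map $h_{2N}$ of §5.1. Coupled orbits remain $C|t|$-close for $2N$ steps. The unmatched mass is at most $C|t|+C\int|\operatorname{Jac}h_{2N}-1|\,d\mu_x$. Now apply (F2) and Lemma 5.2. This works for every $k\le N$.

For the other assertions put $K=3/\theta^2$. Take a partition $\mathcal P$ into at most $N^C$ sets of diameter at most $N^{-K}$, and take $j\asymp\log N$ with $\lambda^j\le N^{-K}$. For a probability measure $\sigma$, write
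$$[\sigma]=(\sigma(P))_{P\in\mathcal P}\in\ell^1,\qquad\sigma^+=\int\mu_z^{1/N}\,d\sigma(z).$$
By (5.6),
$$\mathcal W_N(\sigma,\sigma')\le C\Big(\|[\sigma]-[\sigma']\|_1+\|\sigma-\sigma^+\|+\|\sigma'-\sigma'^+\|+\frac1N\Big).\tag{5.7}$$
If $\sigma=f^l_*\mu_x$ with $l\ge0$, then $\|\sigma-\sigma^+\|\le C/N$. This is because the density of $\sigma$ is log-Lipschitz and the mass within leaf distance $2/N$ of its boundary is $O(1/N)$. By (2.3), the same bound holds on average over $x$ for $\sigma=f^k_*m_x^{f^{-i}\xi}$, $i=0,1$.

The conditional entropies $H_l=H(\mathcal P\mid f^l\xi)$ are nondecreasing and bounded by $C\log N$. So we can choose $k\in[\varepsilon N,2\varepsilon N]$ with
$$H_{k+j}-H_{k-2j}\le C_\varepsilon N^{-1}\log^2N.$$
Put $q(x)=[\delta_{f^kx}]$ and $Q_i=\mathbb E(q\mid f^{-i}\xi)$. Pinsker's inequality gives
$$\int\|Q_i-Q_{-j}\|_1\,dm\le C_\varepsilon N^{-1/2}\log N\qquad(-j\le i\le2j).\tag{5.8}$$

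Consider
$$a(x)=[f^k_*\mu_x],\qquad a'(x)=[f^{k-j}_*\mu_{f^jx}].$$
These are the averages of $q$ against $\mu_x$ and against $f^{-j}_*\mu_{f^jx}$. By (F2), both averaging operators are bounded on $L^1(m)$.

Replacing $q$ by $Q_{2j}$ changes either average by $O(\lambda^j)$, because the atoms of $f^{-2j}\xi$ and their $f^j$-images have diameter $O(\lambda^j)$. Both averages of $Q_{-j}$ equal $Q_{-j}(x)$ whenever $W^u_1(x)\subset(f^j\xi)(x)$. By (2.3), this inclusion fails on a set of measure $O(\lambda^j)$. Thus (5.8) yields
$$\int\big(\|a-Q_{-j}\|_1+\|a'-Q_{-j}\|_1\big)\,dm\le C_\varepsilon N^{-1/2}\log N.\tag{5.9}$$
Assertion (c) follows from (5.7), (5.8) and (5.9).

For $y\in W^u_1(x)$, (5.7) gives
$$D(x,y)\le C\|a(x)-a(y)\|_1+C/N,$$
and $Q_{-j}(x)=Q_{-j}(y)$ unless $x$ belongs to the exceptional set above. For $y\in W^s_1(x)$, we have $d(f^jx,f^jy)\le N^{-K}$. So (5.6) and (5.7) give
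$$D(x,y)\le C\big(\|a(x)-a'(x)\|_1+\|a(y)-a'(y)\|_1+1/N\big).$$

Let $g(x)$ be the sum of the averages of $D(x,\cdot)$ over $W^s_1(x)$ and over $W^u_1(x)$. It is tame by (5.6), and it satisfies the integral bound in (a) by (5.9). The pointwise bound in (a) follows by averaging the triangle inequality over the intersection of the unit leaf balls about $x$ and $y$. ∎

### 5.4. A discrete Stokes argument

**Proposition 5.4.** *If $\sup_{x,n}|S_n(x)|<\infty$, then $f$ is Bernoulli.*

*Proof.* Choose an integer $L\ge4/\theta$ and put $\kappa=1/(2L)$. Then
$$\frac{2a}{1+\theta}-\frac12\le a-2\kappa\qquad\text{for }0\le a\le\tfrac12+\kappa.\tag{5.10}$$
We will apply Lemma 5.1 to finitely many families, whose tameness exponents are independent of the choices below. Fix $t_0<t_1/10$ so small that the factor $N^{C|t|}$ is at most $N^{\kappa/10}$ for $|t|\le10t_0$ in all these applications.

There are arbitrarily small coordinate squares around whose boundary $\oint\alpha\ne0$. Otherwise $\alpha$ would be locally exact, so $E^s\oplus E^u$ would be tangent to a $C^1$ foliation, contradicting accessibility. Fix a coordinate ball $U$, of diameter much smaller than $t_0$, containing such a square. In particular $|\Delta|\le t_0/10$ on $U\times U$.

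Fix $\varepsilon$, and take $D$ and $g$ from Lemma 5.3. In Steps 1–3, constants may depend on $U$, $t_0$ and $\varepsilon$.

**Step 1: transport between center curves.** For $x,y\in U$, define
$$\Gamma(x,y)=\int_{|t|\le4t_0}D(\psi_{t+\Delta(x,y)}x,\psi_ty)\,dt,\qquad\bar g=\int_{|t|\le5t_0}g\circ\psi_t\,dt.$$
The two points in the first integrand are joined by a stable leg and an unstable leg through $\psi_{t+\Delta(x,y)}w(x,y)$. Therefore
$$\Gamma(x,y)\le C\big(\bar g(x)+\bar g(w(x,y))+\bar g(y)\big).$$

Let $1/N\le r\le\operatorname{diam}U$. By (5.2), the average of $\bar g(w(x,y))$ over $x\in B(y,r)$ is at most
$$\frac Cr\int_{|t|\le Cr}(A_{Cr}\bar g)(\psi_ty)\,dt.$$
Apply Lemma 5.1 to $A_{Cr}\bar g$ and to $g$, and use Lemma 5.3(a). We obtain
$$\mathbb E\,\Gamma(x,y)\le CN^{-1/2+\kappa/2}\tag{5.11}$$
for every random pair in $U\times U$ whose law is at most $Cr^{-\dim M}\,\mathbf 1_{\{d(x,y)\le r\}}\,(m\times m)$.

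**Step 2: cheap center translations.** Put
$$e(t)=\int_U\int_{|s|\le2t_0}D(\psi_{s+t}o,\psi_so)\,ds\,dm(o).$$
Subdivide the chosen square into a grid of small mesh $r\ge1/N$. Move each vertex $v$ to
$$v+a+rb_v.$$
Here $a$ is uniform in a fixed tiny ball, the $b_v$ are uniform in the unit ball, and all these variables are independent. The ball for $a$ is so small that the translated squares stay in a compact subset of $U$ and their circulations stay bounded away from zero.

Let $x_0,x_1,x_2,x_3$ be the displaced lower left, lower right, upper left and upper right vertices of a cell. Define
$$\Omega=\Delta(x_0,x_1)+\Delta(x_1,x_3)-\Delta(x_0,x_2)-\Delta(x_2,x_3).$$
By (5.1), $|\Omega|\le Cr^{1+\theta}$.

When we sum $\Omega$ over all cells, the interior edges cancel. By (5.1), the remaining boundary sum equals the integral of $\alpha$ around the translated square, up to $O(r^\theta)$. Here the contribution of the displacements $rb_v$ is $O(r^\theta)$ by summation by parts. There are $O(r^{-2})$ cells, so for a uniformly chosen cell
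$$\mathbb E|\Omega|\ge cr^2.\tag{5.12}$$

Now transport a point of the center curve of $x_3$ to the center curve of $o\in U$ along the two routes
$$x_3\to x_1\to x_0\to o,\qquad x_3\to x_2\to x_0\to o.$$
A step from $y$ to $x$ sends $\psi_ty$ to $\psi_{t+\Delta(x,y)}x$. The two endpoints differ by flow time exactly $\Omega$. By the triangle inequality,
$$e(\pm\Omega)\le\Gamma(x_0,x_1)+\Gamma(x_1,x_3)+\Gamma(x_0,x_2)+\Gamma(x_2,x_3)+2\int_U\Gamma(o,x_0)\,dm(o).$$
Estimate (5.11) applies to the first four terms at a scale comparable to $r$, and to the last at scale $\operatorname{diam}U$. Comparing with (5.12), we find a realization $\tau=|\Omega|$ such that
$$0<\tau\le Cr^{1+\theta},\qquad e(\pm\tau)\le C\tau\,r^{-2}N^{-1/2+\kappa/2}.$$

Apply this with $r\asymp N^{-l\kappa/(1+\theta)}$ for $l=1,\dots,L+1$. By (5.10), we obtain numbers $\tau_l$ with
$$0<\tau_l\le N^{-l\kappa},\qquad e(\pm\tau_l)\le C\tau_l\,N^{l\kappa-3\kappa/2}.\tag{5.13}$$

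**Step 3: arbitrary center translations.** For $|t|\le t_0$, successive division with remainder gives
$$|t|=\sum_{l=1}^{L+1}n_l\tau_l+t',\qquad n_l\tau_l\le N^{-(l-1)\kappa},\qquad0\le t'\le N^{-1/2-\kappa},$$
with integers $n_l\ge0$. By (5.13), $n_l\,e(\pm\tau_l)\le CN^{-\kappa/2}$. By Lemmas 5.3(b) and 5.1, $e(\pm t')\le CN^{-2\kappa/5}$.

Let $F(x)=\int_{|t|\le t_0}D(x,\psi_tx)\,dt$. The triangle inequality now gives
$$\int_U\int_{|s|\le t_0}F(\psi_so)\,ds\,dm(o)\le CN^{-2\kappa/5}.$$

Fix a smaller ball $U'$, a small $s_0>0$, and a Lipschitz function $\chi:M\to[0,1]$, supported in $U$ and equal to $1$ on $\psi_sU'$ for all $|s|\le s_0$. For some $|s|\le s_0$ we have $\int\chi\cdot(F\circ\psi_s)\,dm\le CN^{-2\kappa/5}$. Apply Lemma 5.1 to this integrand with time $-s$. We get $\int_{U'}F\,dm\to0$.

Integrating the triangle inequality over $|t|\le t_0/2$ gives
$$t_0\,D(x,y)\le F(x)+\Gamma(x,y)+F(y).$$
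Together with (5.11), this proves that $\iint_{U'\times U'}D\,dm\,dm\to0$.

**Step 4: conclusion.** Recall that $k\le2\varepsilon N$, that $\varepsilon$ is arbitrary, and that $U'$ does not depend on $\varepsilon$. Step 3 and Lemma 5.3(c) therefore give
$$\iint_{U'\times U'}\delta_N\,dm\,dm\to0,\qquad\int\mathcal W_N\big(m_x^{f^{-1}\xi},m_x^\xi\big)\,dm\to0.$$
Since $m^\xi_{fx}=f_*m_x^{f^{-1}\xi}$, the second limit shows that $\delta_N\circ(f\times f)-\delta_N\to0$ in $L^1$.

Hence $\delta_N\to0$ in measure on every iterate of $U'\times U'$ under $f\times f$. By (F3), $f\times f$ is ergodic, so these iterates cover $M\times M$ modulo zero. The functions $\delta_N$ are uniformly bounded, and Lemma 2.3 applies. ∎

Propositions 4.3 and 5.4 together prove Theorem A. ∎
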